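\document​class{amsart}

\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\Ru}{R_{\mathrm{u}}}
\DeclareMathOperator{\gfd}{gfd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{A closed orbit criterion for Donkin subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a reductive group acts on an affine scheme whose coordinate ring has a good filtration, then the stabilizer of every closed orbit is a Donkin subgroup. In particular, in every characteristic, tilting modules remain tilting on restriction to the fixed points of any completely reducible group of automorphisms. The proof uses no classification.
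\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Donkin subgroups}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. A $G$-module is called \emph{good} if it has a filtration by dual Weyl modules, and a finite-dimensional module is \emph{tilting} if it and its dual are good. Good modules have no higher cohomology, and their invariants are computed by the same character formulas as in characteristic $0$. For this reason one wants to know which operations preserve them. Tensor product does, by a theorem of Wang, Donkin and Mathieu~\cite{donkin,mathieu}. Restriction to a reductive subgroup often does not.

We call a smooth closed subgroup $H \subset G$ a \emph{Donkin subgroup} if $H^\circ$ is reductive, the order of $H/H^\circ$ is prime to $p$, and every good $G$-module is good as an $H^\circ$-module. The last condition holds if and only if tilting modules restrict to tilting modules.

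Donkin subgroups have so far been found one family at a time; see Table~\ref{tab:summary}, and Hague--McNinch~\cite{hm} for further examples. Levi subgroups were treated by Donkin and Mathieu. Brundan~\cite{brundan} conjectured that the centralizer of a graph automorphism, or of an involution if $p \neq 2$, is a Donkin subgroup. This was checked type by type by Brundan and van der Kallen~\cite{vdk01}. Fargues--Scholze~\cite[\S VIII.5]{fs} gave a uniform argument for the fixed points of a finite solvable group of order prime to $p$, which they need for their study of the stack of Langlands parameters.

Achar--Louren{\c c}o--Richarz--Riche~\cite[\S 1.6]{alrr} name Brundan's conjecture as the motivation for their modular ramified Satake equivalence. They ask for a proof that explains why it holds, and whether the coprimality hypothesis of Fargues--Scholze can be removed. We answer both questions with a general criterion, which accounts for all the families in the table.

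\begin{table}
\begin{center}
\footnotesize
\begin{tabular}{llll}
\textit{Subgroup} & \textit{Condition} & \textit{Proof} & \textit{Reference} \\
\hline
Levi subgroup & none & uniform & \cite{mathieu} \\
fixed by a graph automorphism & none & by cases & \cite{brundan,vdk01} \\
fixed by an involution & $p \neq 2$ & by cases & \cite{brundan,vdk01} \\
fixed by a finite solvable group $\Gamma$ & $p \nmid |\Gamma|$ & uniform & \cite{fs} \\
reductive centralizer of a nilpotent & standard hypotheses & by cases & \cite{ah} \\
fixed by any completely reducible $\Gamma$ & none & uniform & this paper \\
closed orbit in a good scheme & none & uniform & this paper \\
\end{tabular}
\end{center}
\bigskip
\caption{Some families of Donkin subgroups}\label{tab:summary}
\end{table}

\subsection{Closed orbits}

By a \emph{good $G$-scheme} we mean an affine $k$-scheme $X$ of finite type with a $G$-action such that $k[X]$ is a good $G$-module. Stabilizers, intersections of subgroups and groups of fixed points are always given their reduced structure.

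\begin{thm}
\label{thm:main}
For a smooth closed subgroup $H \subset G$, the following are equivalent:
\begin{enumerate}
\item \label{it:main-1} $H$ is a Donkin subgroup;
\item \label{it:main-2} $G/H$ is a good $G$-scheme;
\item \label{it:main-3} there is a finite $G$-equivariant morphism from $G/H$ to a good $G$-scheme.
\end{enumerate}
In particular, if $X$ is a good $G$-scheme and the orbit of $x \in X(k)$ is closed, then the stabilizer $G_x$ is a Donkin subgroup.
\end{thm}

The equivalence of \eqref{it:main-1} and \eqref{it:main-2} is well known. What is new is that \eqref{it:main-3} suffices. We make no assumption on $p$, on the singularities of $X$, on the separability of the orbit or on its ideal. Thus the Donkin subgroups are exactly the stabilizers of closed orbits in good schemes. Such schemes are plentiful: they include $G$ itself, with any twisted conjugation action, and they are stable under products.

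\subsection{Fixed points of groups of automorphisms}

Let $\Gamma$ be any group acting on $G$ by automorphisms of algebraic groups. Following Serre~\cite{serre}, we call the action \emph{completely reducible} if every $\Gamma$-stable parabolic subgroup of $G$ has a $\Gamma$-stable Levi factor. A subgroup of $G$ is \emph{$G$-completely reducible} if its action by conjugation is completely reducible. For subgroups of $\mathrm{GL}(V)$ this says that $V$ is semisimple.

\begin{thm}
\label{thm:fixed}
If $\Gamma$ acts completely reducibly on $G$, then $G^\Gamma$ is a Donkin subgroup. This applies in particular in each of the following cases:
\begin{enumerate}
\item \label{it:fixed-1} $\Gamma$ stabilizes a Borel subgroup and a maximal torus in it, for instance a pinning;
\item \label{it:fixed-2} $\Gamma$ is finite of order prime to $p$;
\item \label{it:fixed-3} $\Gamma$ is a $G$-completely reducible subgroup, acting by conjugation.
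\end{enumerate}
\end{thm}

Case \eqref{it:fixed-1} contains the theorem on Levi subgroups, and cases \eqref{it:fixed-1} and \eqref{it:fixed-2} together contain Brundan's conjecture. Both solvability and coprimality have disappeared from the theorem of Fargues--Scholze. Some hypothesis is needed in their place, since the centralizer of a nontrivial unipotent element is not reductive.

To our knowledge case \eqref{it:fixed-3} is new. It says that every closed point of the character stack $G^n/G$ has a Donkin stabilizer, also for exceptional groups in bad characteristic. In the same way, the theorem applies to the centralizer of any semisimple Langlands parameter, local or global, with coefficients in $k$.

\subsection{Comments on the proof}

The failure of a module $M$ to be good is measured by its \emph{good filtration dimension} $\gfd(M)$, introduced by Friedlander--Parshall~\cite{fp}. We never prove directly that this number vanishes. We show instead that it is bounded, and that tensor powers would make it grow.

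The bound comes from Theorem~\ref{thm:finite}: on a good $G$-scheme, every equivariant coherent sheaf has finite good filtration dimension. This was proved by van der Kallen~\cite{vdk06} for large $p$ and by Srinivas--van der Kallen~\cite{svdk} for $\mathrm{GL}_n$. We follow their strategy of degenerating to a multigraded situation. The difference is that we work on a single flag variety rather than on a product, so that all equivariant coherent sheaves are homogeneous vector bundles. This gives the result for all $G$ and all $p$. Under condition~\eqref{it:main-3} it yields one bound for the good filtration dimension over $H^\circ$ of \emph{all} good $G$-modules.

The growth comes from Theorem~\ref{thm:square}, which states that
\[
\gfd(M \otimes M) = 2\gfd(M)
\]
for every finite-dimensional $M$. In particular $M$ is good as soon as $M \otimes M$ is good. The key lemma adapts an argument that Mazorchuk--Ovsienko~\cite{mo} used to compute the global dimension of quasi-hereditary algebras with a duality.

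Tensor powers of good $G$-modules are good, so these two statements are compatible only if the bound is $0$.

\begin{rmk}
The proof is algebraic, and takes the tensor product theorem as input. It does not proceed through nearby cycles, as proposed in~\cite{alrr}; rather, it has a consequence for nearby cycles, see Corollary~\ref{cor:nearby}. We also stress that our results concern reduced stabilizers. We do not know whether an \emph{inseparable} closed orbit in a good scheme is itself always good.
\end{rmk}

\subsection{Contents}

Section~\ref{sec:gfd} recalls what we need about good filtrations. The growth statement is proved in Section~\ref{sec:square} and the finiteness statement in Section~\ref{sec:finite}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:criterion} and Theorem~\ref{thm:fixed} in Section~\ref{sec:fixed}. Section~\ref{sec:complements} contains further applications, including a version for orbits that are not closed.

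\section{Good filtration dimension}
\label{sec:gfd}

\subsection{Notation and standard facts}
\label{ss:facts}

All modules are rational and of at most countable dimension. Fix a maximal torus $T \subset G$ and a Borel subgroup $B \supset T$, whose roots are the negative roots. For a dominant weight $\lambda$, the dual Weyl module is
\[
\nabla(\lambda)=\ind_B^G(\lambda)=\sH^0(G/B,\cL(\lambda)).
\]
We add a subscript when another group is meant. We use the following facts, for which we refer to~\cite{jantzen}.

\begin{enumerate}
\item[(F1)] A module $M$ is good if and only if $\sH^i(G,M \otimes \nabla(\lambda))=0$ for all $i>0$ and all dominant $\lambda$. In particular good modules have no higher cohomology. (See \cite[II.4.13, II.4.16]{jantzen}, and~\cite{friedlander} in infinite dimension.)
\item[(F2)] The tensor product of two good modules is good~\cite[II.4.21]{jantzen}.
\item[(F3)] The $(G \times G)$-module $k[G]$ has a filtration with subquotients of the form $\nabla(\lambda) \boxtimes \nabla(\mu)$~\cite[II.4.20]{jantzen}.
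\item[(F4)] For dominant $\lambda,\mu$ we have $\sH^{i}(G/B,\cL(\lambda))=0$ for $i>0$, and multiplication $\nabla(\lambda) \otimes \nabla(\mu) \to \nabla(\lambda+\mu)$ is surjective~\cite[II.4.5, II.14.20]{jantzen}.
\item[(F5)] For a smooth closed subgroup $H$, the quotient $G/H$ is affine if and only if $H^\circ$ is reductive~\cite{richardson77}. In this case $\ind_H^G$ is exact, and
\[
\sH^i(G, N \otimes \ind_H^G V) \cong \sH^i(H, N \otimes V)
\]
for any $G$-module $N$ and any $H$-module $V$~\cite[I.3.6, I.4.6, I.5.13]{jantzen}.
\end{enumerate}

The good filtration dimension of a $G$-module $M$ is
\[
\gfd(M) = \sup \{ i \geq 0 \mid \sH^i(G, M \otimes \nabla(\lambda)) \neq 0 \text{ for some dominant } \lambda \},
\]
where the supremum of the empty set is $0$. We write $\gfd_H$ for the same invariant attached to another connected reductive group $H$.

Thus $M$ is good if and only if $\gfd(M)=0$. If $N$ is good, then $\sH^i(G,M \otimes N)=0$ for $i>\gfd(M)$. Since cohomology commutes with direct limits, for any exhaustive filtration $0=M_{-1} \subset M_0 \subset M_1 \subset \cdots$ of $M$ we have
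\begin{equation}
\label{eqn:filtration}
\gfd(M) \leq \sup_j \gfd(M_j/M_{j-1}).
\end{equation}

\subsection{Tilting complexes}

Tilting modules are stable under duals, tensor products and direct summands, and are determined up to isomorphism by their characters~\cite[Chapter~II.E]{jantzen}. They generate the bounded derived category of finite-dimensional modules and have no higher extensions between them. Hence every finite-dimensional module is isomorphic, in the derived category, to a bounded complex of tilting modules.

A morphism of finite-dimensional modules is \emph{radical} if none of its components between indecomposable summands is an isomorphism. Radical morphisms form a two-sided ideal, stable under duality. This ideal does not contain the identity of a nonzero module.

\begin{lem}
\label{lem:complex}
Let $M \neq 0$ be a finite-dimensional module and let $d=\gfd(M)$. Then $d$ is finite, and $M$ is isomorphic in the derived category to a bounded complex $C$ of tilting modules with radical differentials, such that $C^d \neq 0$ and $C^i=0$ for $i>d$.
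\end{lem}

\begin{proof}
Choose a bounded complex $C$ of tilting modules representing $M$, of minimal total dimension. Its differentials are radical, since otherwise we could split off a contractible summand. Let $e \geq 0$ be the largest degree with $C^e \neq 0$. If $N$ is good, the terms of $C \otimes N$ are acyclic by (F1) and (F2), so
\begin{equation}
\label{eqn:compute}
\sH^i(G, M \otimes N) = \sH^i \bigl( (C \otimes N)^G \bigr).
\end{equation}
This shows that $d \leq e$. For $N=(C^e)^*$ and $i=e$, the right-hand side is the quotient of $\End_G(C^e)$ by the endomorphisms that factor through the differential $C^{e-1} \to C^e$. These are radical, so the quotient is nonzero. Hence $d \geq e$.
\end{proof}

The tensor product of two such complexes is again a complex of tilting modules. For finite-dimensional $M$ and $N$ we thus recover the inequality of~\cite{fp}:
\begin{equation}
\label{eqn:subadditive}
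\gfd(M \otimes N) \leq \gfd(M)+\gfd(N).
\end{equation}

\section{Tensor powers}
\label{sec:square}

\subsection{Statement}

\begin{thm}
\label{thm:square}
For any finite-dimensional $G$-module $M$ we have
\[
\gfd(M \otimes M)=2\gfd(M).
\]
In particular, if the numbers $\gfd(M^{\otimes m})$, $m \geq 1$, are bounded, then $M$ is good.
\end{thm}

\subsection{A nonvanishing lemma}

Let $\tau$ be a Chevalley involution of $G$, that is, an automorphism with $\tau^2=1$ which acts on $T$ by inversion; see~\cite[II.1.16]{jantzen}. We write $M^\tau$ for the twist of $M$ by $\tau$. Twisting by an automorphism permutes the dual Weyl modules, so it preserves tilting modules and $\gfd$. If $Q$ is tilting, then $Q^\tau$ and $Q^*$ are tilting modules with the same character, and therefore
\begin{equation}
\label{eqn:tau-dual}
Q^\tau \cong Q^*.
\end{equation}

\begin{lem}[cf.~\cite{mo}]
\label{lem:nonvanishing}
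Let $M \neq 0$ be finite-dimensional, with $\gfd(M)=d$. Then $\sH^{2d}(G, M \otimes M^\tau) \neq 0$. In particular $\gfd(M \otimes M^\tau) \geq 2d$.
\end{lem}

\begin{proof}
Let $C$ be as in Lemma~\ref{lem:complex}, and denote its last differential by $\partial \colon Q' \to Q$, where $Q=C^d$. The complex $C \otimes C^\tau$ consists of tilting modules and represents $M \otimes M^\tau$. So $\sH^{2d}(G, M \otimes M^\tau)$ is the cokernel of the map
\[
(Q' \otimes Q^\tau)^G \oplus (Q \otimes (Q')^\tau)^G \to (Q \otimes Q^\tau)^G
\]
induced by $\partial \otimes 1$ and $\pm 1 \otimes \partial^\tau$. Fix an isomorphism $\phi \colon Q^\tau \to Q^*$ as in~\eqref{eqn:tau-dual}, and use it to identify the target with $\End_G(Q)$.

The first summand is then $\Hom_G(Q,Q')$, and its image consists of the endomorphisms $\partial \circ f$. The second summand is $\Hom_G(((Q')^\tau)^*,Q)$, and its image consists of the endomorphisms $f \circ \partial'$, where $\partial' \colon Q \to ((Q')^\tau)^*$ is the transpose of $\phi \circ \partial^\tau$. Both $\partial$ and $\partial'$ are radical. Hence the image consists of radical endomorphisms, and does not contain $\mathrm{id}_Q$.
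\end{proof}

\subsection{Proof of Theorem~\ref{thm:square}}

We may assume that $M \neq 0$. Set $d=\gfd(M)$ and $N=M \otimes M^\tau$. Lemma~\ref{lem:nonvanishing}, applied first to $M$ and then to $N$, gives
\[
\gfd(N \otimes N^\tau) \geq 2\gfd(N) \geq 4d.
\]
Reordering the factors, we have $N \otimes N^\tau \cong (M \otimes M) \otimes (M \otimes M)^\tau$. By~\eqref{eqn:subadditive} it follows that
\[
4d \leq 2\gfd(M \otimes M) \leq 4d,
\]
which proves the equality. By induction $\gfd(M^{\otimes 2^j})=2^j d$ for all $j$, and this is bounded only if $d=0$. \qed

\section{Modules over good algebras}
\label{sec:finite}

\subsection{Statement}

By a \emph{$G$-algebra} we mean a finitely generated commutative $k$-algebra $A$ on which $G$ acts rationally by algebra automorphisms. An \emph{$(A,G)$-module} is an $A$-module $M$ with a structure of $G$-module such that $A \otimes M \to M$ is equivariant. It is \emph{finite} if it is finitely generated over $A$. In that case it is generated by a finite-dimensional $G$-submodule.

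\begin{thm}
\label{thm:finite}
Let $A$ be a good $G$-algebra and let $M$ be a finite $(A,G)$-module. Then $\gfd(M)<\infty$.
\end{thm}

We first treat the multicones over flag varieties, and then reduce to that case.

\subsection{Multicones}

Let $\lambda_1,\dots,\lambda_s$ be dominant weights, not necessarily distinct. For $n \in \N^s$ write $n\lambda=\sum_i n_i \lambda_i$, and consider the $\N^s$-graded algebra
\[
R = R(\lambda_1,\dots,\lambda_s) = \bigoplus_{n \in \N^s} \nabla(n\lambda).
\]
By (F4) we have $R_m R_n=R_{m+n}$. So $R$ is a quotient of the polynomial ring $S=\bigotimes_i \Sym \nabla(\lambda_i)$, and in particular it is a $G$-algebra.

Let $P \supset B$ be the parabolic subgroup whose Levi factor $L \supset T$ has as simple coroots those that are orthogonal to every $\lambda_i$. The line bundles $\cL(\lambda_i)$ descend to $G/P$, and their tensor product is very ample there~\cite[II.8.5]{jantzen}. Hence their sections embed $G/P$ in a product of $s$ projective spaces, with multihomogeneous coordinate ring $R$.

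\begin{lem}
\label{lem:large-degrees}
Let $M$ be a finite $(R,G)$-module with a compatible $\N^s$-grading by $G$-submodules. There are integers $c$ and $d$ such that $\gfd(M_n) \leq d$ whenever $n_i \geq c$ for all $i$.
\end{lem}

\begin{proof}
The module $M$ defines a $G$-equivariant coherent sheaf $\cF$ on $G/P$. Take a finite graded free resolution of $M$ over $S$. If all $n_i$ are large, then after twisting by $n$ the line bundles in the associated resolution of $\cF$ have nonnegative multidegree. Therefore
\[
M_n = \sH^0(G/P, \cF \otimes \cL(n\lambda)), \qquad \sH^{j}(G/P, \cF \otimes \cL(n\lambda))=0 \quad \text{for } j>0.
\]
Since $G$ acts transitively on $G/P$, the sheaf $\cF$ is the vector bundle attached to a finite-dimensional $P$-module $F$. For such $n$ and any dominant $\nu$ we deduce that
\begin{equation}
\label{eqn:P-cohomology}
\sH^j(G, M_n \otimes \nabla(\nu)) = \sH^j(P, F \otimes n\lambda \otimes \nabla(\nu)).
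\end{equation}

The composition factors of $F$ are $L$-modules. By Lemma~\ref{lem:complex} for $L$, each of them is represented by a bounded complex of tilting $L$-modules. Choose $d$ such that all these complexes vanish in degrees $>d$. Their terms are filtered by modules $\nabla_L(\mu)$, with $\mu$ in a finite set which does not depend on $n$.

Each simple coroot of $G$ that is not a coroot of $L$ pairs positively with some $\lambda_i$. So if all $n_i$ are large, the weights $\mu+n\lambda$ are dominant for $G$. By (F4) for $L$ and for $G$, and by (F1), we then have for $j>0$
\begin{align*}
\sH^j(P, \nabla_L(\mu) \otimes n\lambda \otimes \nabla(\nu)) &= \sH^j(B, (\mu+n\lambda) \otimes \nabla(\nu)) \\
&= \sH^j(G, \nabla(\mu+n\lambda) \otimes \nabla(\nu)) = 0.
\end{align*}
Thus the terms of our complexes become $P$-acyclic after tensoring with $n\lambda \otimes \nabla(\nu)$. It follows that~\eqref{eqn:P-cohomology} vanishes for $j>d$.
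\end{proof}

\begin{prop}
\label{prop:multicone}
Theorem~\ref{thm:finite} holds for $A=R(\lambda_1,\dots,\lambda_s)$.
\end{prop}

\begin{proof}
We argue by induction on $s$. The case $s=0$ is Lemma~\ref{lem:complex}.

Let $V \subset M$ be a finite-dimensional $G$-submodule which generates $M$. Order $\N^s$ by total degree, and then lexicographically. This order is compatible with addition and has the order type of $\N$. The $G$-submodules
\[
M_{\leq n}=\sum_{m \leq n} R_m V
\]
form an exhaustive filtration of $M$, whose associated graded is a graded quotient of $R \otimes V$. By~\eqref{eqn:filtration} we may therefore assume that $M$ itself is a graded quotient of $R \otimes V$, with $V$ in degree $0$.

Let $c$ be as in Lemma~\ref{lem:large-degrees}. That lemma bounds $\gfd(M_n)$ when all $n_i \geq c$. Every other $M_n$ is a direct summand of one of the finitely many modules
\[
M^{i,a}=\bigoplus_{n_i=a} M_n, \qquad 1 \leq i \leq s, \quad 0 \leq a<c.
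\]
Let $R'$ be the multicone obtained by omitting $\lambda_i$. Then $M^{i,a}$ is a quotient of $R' \otimes \nabla(a\lambda_i) \otimes V$, so it is a finite $(R',G)$-module. By induction it has finite good filtration dimension. Hence $\gfd(M_n)$ is bounded independently of $n$.
\end{proof}

\subsection{The general case}

Let $U^+$ be the unipotent radical of the Borel subgroup opposite to $B$. Define the height of a weight to be its pairing with the sum of the positive coroots. For a $G$-algebra $A$ and $m \geq 0$, let $A_{\leq m}$ be the largest $G$-submodule all of whose weights have height at most $m$. This is an exhaustive multiplicative filtration. We use two results of Grosshans~\cite{grosshans}, see also~\cite[\S 2]{vdk06}:
\begin{itemize}
\item the algebra $A^{U^+}$ is finitely generated;
\item if $A$ is good, there is an isomorphism of $G$-algebras $\gr A \cong \ind_B^G(A^{U^+})$, where $B$ acts on $A^{U^+}$ through its quotient $T$.
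\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Choose generators of $A^{U^+}$ which are weight vectors, of weights $\lambda_1,\dots,\lambda_s$. These weights are dominant. We obtain a $T$-equivariant surjection of algebras $k[x_1,\dots,x_s] \to A^{U^+}$, which splits as a map of $T$-modules. Applying $\ind_B^G$ gives a surjection of $G$-algebras
\[
R(\lambda_1,\dots,\lambda_s) \twoheadrightarrow \gr A.
\]
Let $V \subset M$ be a finite-dimensional $G$-submodule which generates $M$, and filter $M$ by the submodules $A_{\leq m} V$. Then $\gr M$ is generated over $\gr A$ by the image of $V$, so it is a finite $(R(\lambda_1,\dots,\lambda_s),G)$-module. We conclude by Proposition~\ref{prop:multicone} and~\eqref{eqn:filtration}.
\end{proof}

\section{The closed orbit criterion}
\label{sec:criterion}

\subsection{Dual Weyl modules for a subgroup}

Let $H \subset G$ be a connected reductive subgroup, with Borel subgroup $B_H$ and maximal torus $T_H \subset B_H$. After conjugation we may assume that $T_H \subset T$. To bound $\gfd_H$ we must control all dual Weyl modules of $H$ at once. We do this by means of the algebra
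\[
R_H=\bigoplus_{\mu \text{ dominant}} \nabla_H(\mu).
\]

\begin{lem}
\label{lem:cox}
There are a good $G$-algebra $E$ and an $H$-equivariant homomorphism of algebras $E \to R_H$ such that $R_H$ is a finitely generated $E$-module.
\end{lem}

\begin{proof}
Choose a positive definite form $(-,-)$ on $X_*(T) \otimes \Q$ which is invariant under the Weyl group of $G$. Cocharacters of $T$ that are conjugate under $G$ are conjugate under the Weyl group. Hence the restriction of the form to $X_*(T_H) \otimes \Q$ is invariant under the Weyl group of $H$.

Let $\mu$ be a nonzero dominant weight of $H$. We can find a cocharacter $\nu$ of $T_H$ and an integer $a \geq 1$ such that $\lambda=(\nu,-)$ is a character of $T$ and $\lambda|_{T_H}=a\mu$. For a root $\alpha$ of $G$ or of $H$, invariance of the form shows that $\langle \alpha,\nu \rangle$ has the same sign as $(\nu,\alpha^\vee)=\langle \lambda,\alpha^\vee \rangle$.

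Let $Q \subset G$ be the parabolic subgroup consisting of those $g$ for which $\nu(t)^{-1} g \nu(t)$ has a limit as $t \to 0$. Its roots are the $\alpha$ with $\langle \alpha,\nu \rangle \leq 0$. By the previous paragraph, $Q$ contains $B_H$ and $\lambda$ extends to a character of $Q$, which is dominant with respect to any Borel subgroup between $T$ and $Q$. So the line bundle $\cL(\lambda)$ on $G/Q$ is globally generated, and
\[
E_\mu=\bigoplus_{n \geq 0} \sH^0(G/Q,\cL(n\lambda))
\]
is a good $G$-algebra by (F4).

Pulling back along $H/B_H \to G/Q$ gives an $H$-equivariant homomorphism
\[
E_\mu \to \bigoplus_{n \geq 0} \nabla_H(na\mu) \subset R_H.
\]
The sections coming from $\sH^0(G/Q,\cL(\lambda))$ generate the line bundle $\cL(a\mu)$ on the projective variety $H/B_H$. Hence the section ring $\bigoplus_n \nabla_H(na\mu)$ is finite over $E_\mu$. It contains the $a$-th power of every element of $\nabla_H(\mu)$, so these elements are integral over $E_\mu$.

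Now let $\mu_1,\dots,\mu_r$ be nonzero weights generating the monoid of dominant weights of $H$, and set $E=E_{\mu_1} \otimes \cdots \otimes E_{\mu_r}$. This algebra is good by (F2). By (F4), the algebra $R_H$ is generated by the finite-dimensional spaces $\nabla_H(\mu_j)$, which are integral over $E$. It is therefore finite over $E$.
\end{proof}

\subsection{A uniform bound}

\begin{prop}
\label{prop:bound}
Let $H \subset G$ be a connected reductive subgroup. Assume that there is a finite equivariant morphism from $G/H$ to a good $G$-scheme $X$. Then there is an integer $b$ such that $\gfd_H(N) \leq b$ for every good $G$-module $N$.
\end{prop}

\begin{proof}
Let $E$ be as in Lemma~\ref{lem:cox}, and let $V \subset R_H$ be a finite-dimensional $H$-submodule which generates $R_H$ over $E$. Apply the exact functor $\ind_H^G$ to the surjection $E \otimes V \to R_H$. By the tensor identity we obtain a surjection
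\[
E \otimes \ind_H^G V \twoheadrightarrow \ind_H^G R_H,
\]
which is linear over $E \otimes k[G/H]$. The module $\ind_H^G V$ is the module of sections of a vector bundle on the affine variety $G/H$. It is thus finitely generated over $k[G/H]$, and hence over $k[X]$.

It follows that $\ind_H^G R_H$ is a finite $(E \otimes k[X],G)$-module. The algebra $E \otimes k[X]$ is good by (F2), so $b=\gfd(\ind_H^G R_H)$ is finite by Theorem~\ref{thm:finite}. For a good $G$-module $N$ and $i>b$, (F5) gives
\[
\bigoplus_{\mu} \sH^i(H, N \otimes \nabla_H(\mu)) = \sH^i(G, N \otimes \ind_H^G R_H)=0. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume~\eqref{it:main-1}. Then $G/H$ is affine by (F5). As $|H/H^\circ|$ is prime to $p$, for $i>0$ we have
\[
\sH^i(G, k[G/H] \otimes \nabla(\lambda)) = \sH^i(H,\nabla(\lambda)) = \sH^i(H^\circ,\nabla(\lambda))^{H/H^\circ}=0.
\]
This proves~\eqref{it:main-2}, which clearly implies~\eqref{it:main-3}.

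Assume~\eqref{it:main-3}, and let $G/H \to X$ be the given morphism. Then $G/H$ is affine, so $H^\circ$ is reductive. The morphism $G/H^\circ \to X$ is also finite, so Proposition~\ref{prop:bound} applies to $H^\circ$. Let $N$ be a dual Weyl module of $G$. All its tensor powers are good $G$-modules by (F2), and therefore
\[
\gfd_{H^\circ}(N^{\otimes m}) \leq b \qquad \text{for all } m \geq 1.
\]
By Theorem~\ref{thm:square} for the group $H^\circ$, the module $N$ is good for $H^\circ$. By~\eqref{eqn:filtration} the same holds for every good $G$-module.

It remains to treat the component group. If $p$ divides its order, choose a subgroup $H^\circ \subset H_1 \subset H$ with $H_1/H^\circ \cong \Z/p\Z$. Since $H^\circ$ has no higher cohomology with trivial coefficients, we have
\[
\sH^i(G,k[G/H_1])=\sH^i(H_1,k)=\sH^i(\Z/p\Z,k) \neq 0
\]
for all $i$. But $k[G/H_1]$ is a finite $(k[X],G)$-module, so this contradicts Theorem~\ref{thm:finite}. We have proved~\eqref{it:main-1}.

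Finally, let $x$ be a point of a good $G$-scheme $X$ with closed orbit. The orbit, with its reduced structure, is the quotient of $G$ by the scheme-theoretic stabilizer of $x$. The map from $G/G_x$ to this quotient is finite. So $G/G_x \to X$ is finite, and $G_x$ satisfies~\eqref{it:main-3}. \qed

\section{Fixed points}
\label{sec:fixed}

\subsection{Cocharacters}

For a cocharacter $\lambda$ of $G$, let $P_\lambda$ be the parabolic subgroup of those $g$ for which $\lambda(t)g\lambda(t)^{-1}$ has a limit as $t \to 0$. Its unipotent radical $U_\lambda$ consists of the elements for which the limit is $1$. The centralizer $L_\lambda$ of $\lambda$ is a Levi factor, and $U_\lambda$ acts simply transitively on the set of Levi factors.

We use the Hilbert--Mumford theorem in the following form, due to Kempf~\cite[Theorem~1.4 and Corollary~3.5]{kempf}.

\begin{enumerate}
\item[(F6)] Let $x$ be a point of an affine $G$-scheme of finite type whose orbit is not closed. Then there is a cocharacter $\lambda$ such that $\lim_{t \to 0} \lambda(t) \cdot x$ exists and lies outside $G \cdot x$, and such that $G_x \subset P_\lambda$.
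\end{enumerate}

\begin{lem}
\label{lem:cocharacters}
Let $\lambda,\mu$ be cocharacters of $G$ such that $c(t)=\lambda(t)\mu(t)^{-1}$ has a limit in $G$ as $t \to 0$. Then $P_\lambda=P_\mu$, and $\mu$ is conjugate to $\lambda$ under $U_\lambda$.
\end{lem}

\begin{proof}
Conjugation by $\lambda(t)$ and by $\mu(t)$ differ by conjugation by $c(t)$, so $P_\lambda=P_\mu$. Choose $u \in U_\lambda$ with $uL_\mu u^{-1}=L_\lambda$, and set $\mu'=u\mu u^{-1}$. Both $\lambda$ and $\mu'$ are central in $L_\lambda$, so
\[
\lambda(t)\mu'(t)^{-1}=\bigl( \lambda(t)u\lambda(t)^{-1} \bigr) \, c(t) \, u^{-1}
\]
is a cocharacter of a torus. It has a limit as $t \to 0$, so it is trivial.
\end{proof}

\subsection{Twisted conjugation}

The link between complete reducibility and closed orbits of tuples goes back to Richardson~\cite{richardson88} and Bate--Martin--R{\"o}hrle~\cite{bmr}. We include the argument, since we allow arbitrary groups of automorphisms.

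\begin{prop}
\label{prop:closed}
If $\Gamma$ acts completely reducibly on $G$, then $G^\Gamma$ is the stabilizer of a point with closed orbit in a good $G$-scheme.
\end{prop}

\begin{proof}
Each element of $\Gamma$ has a closed fixed locus in $G$ and in the variety of all parabolic subgroups of $G$. By noetherianity there are $\theta_1,\dots,\theta_n \in \Gamma$ whose common fixed points in both varieties are those of $\Gamma$. Let $G$ act on $X=G^n$ by
\[
g \cdot (x_1,\dots,x_n)=\bigl( g x_1 \theta_1(g)^{-1}, \dots, g x_n \theta_n(g)^{-1} \bigr).
\]
By (F3), the $G$-module $k[X]$ is filtered by tensor products of dual Weyl modules. So $X$ is good by (F2). The stabilizer of $x=(1,\dots,1)$ is $G^\Gamma$.

Let $\lambda$ be a cocharacter such that $\lambda(t) \cdot x$ has a limit. By (F6) it suffices to show that this limit lies in $G \cdot x$. By Lemma~\ref{lem:cocharacters}, each $\theta_i \circ \lambda$ is conjugate to $\lambda$ under $U_\lambda$, and $P_\lambda$ is stable under each $\theta_i$. Hence $P_\lambda$ is stable under $\Gamma$. By assumption it has a $\Gamma$-stable Levi factor $uL_\lambda u^{-1}$, with $u \in U_\lambda$.

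Set $\lambda'=u\lambda u^{-1}$. The cocharacter $\theta_i \circ \lambda'$ is conjugate to $\lambda'$ under $U_\lambda$, and has the same centralizer. By simple transitivity it equals $\lambda'$. Thus $\lambda'$ fixes $x$; in other words, $\lambda$ fixes $u^{-1} \cdot x$. Therefore
\[
\lambda(t) \cdot x=\bigl( \lambda(t)u\lambda(t)^{-1} \bigr) \cdot (u^{-1} \cdot x)
\]
tends to $u^{-1} \cdot x$, which lies in $G \cdot x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fixed}}

The first assertion follows from Proposition~\ref{prop:closed} and Theorem~\ref{thm:main}. It remains to check that the three listed actions are completely reducible. In case~\eqref{it:fixed-3} this is the definition. In the other two cases, let $P$ be a $\Gamma$-stable parabolic subgroup.

In case~\eqref{it:fixed-1} we may assume that $\Gamma$ stabilizes $B$ and $T$. By the Bruhat decomposition, the $B$-conjugacy class of $P$ contains a unique parabolic subgroup $P'$ containing $T$. By uniqueness $P'$ is $\Gamma$-stable. So are its Levi factor $L'$ containing $T$ and the opposite parabolic subgroup $P''$ with the same Levi factor. There is a unique $u \in \Ru(B) \cap \Ru(P'')$ with $P=uP'u^{-1}$. This element is fixed by $\Gamma$, so $uL'u^{-1}$ is a $\Gamma$-stable Levi factor of $P$.

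In case~\eqref{it:fixed-2}, the Levi factors of $P$ form a $\Gamma$-equivariant torsor under the abstract group $\Ru(P)(k)$. This group is nilpotent, and its exponent is a power of $p$. As $|\Gamma|$ is prime to $p$, induction along the lower central series shows that $\sH^1(\Gamma,\Ru(P)(k))$ is trivial. So the torsor has a fixed point. \qed

\section{Complements}
\label{sec:complements}

\subsection{Orbits that are not closed}

Closedness of the orbit can be traded for a condition on the stabilizer alone.

\begin{thm}
\label{thm:any-orbit}
Let $x$ be any $k$-point of a good $G$-scheme $X$. If $H=G_x^\circ$ is $G$-completely reducible, then it is a Donkin subgroup.
\end{thm}

\begin{proof}
Let $S$ be a maximal torus of $C_G(H)$, and set $L=C_G(S)$. By~\cite[Corollary~3.5]{bmr}, $H$ is reductive and lies in no proper parabolic subgroup of $L$. The connected center $Z$ of $H$ is a central torus of $C_G(H)$, so it lies in $S$ and is central in $L$.

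Consider $G'=Z \cdot [L,L]$. This is a connected reductive group which contains $H$ and has connected center $Z$. The group $L$ is a Donkin subgroup of $G$ by Theorem~\ref{thm:fixed}\eqref{it:fixed-1}. Dual Weyl modules of $L$ restrict to dual Weyl modules of $G'$, so $G'$ is a Donkin subgroup of $G$ as well. In particular $X$ is a good $G'$-scheme.

Suppose that $G' \cdot x$ is not closed, and let $\lambda$ be a cocharacter of $G'$ as in (F6). The parabolic subgroup of $L$ defined by $\lambda$ contains $H$, so it equals $L$. Then $\lambda$ is central in $G'$, so it factors through $Z$ and fixes $x$. This contradicts the choice of $\lambda$. Hence $G' \cdot x$ is closed. By Theorem~\ref{thm:main}, $H=(G'_x)^\circ$ is a Donkin subgroup of $G'$, and thus of $G$.
\end{proof}

For example, the connected centralizer of an \emph{arbitrary} set of automorphisms of $G$ is a Donkin subgroup whenever it is $G$-completely reducible. Indeed, it is a connected stabilizer in a scheme $G^n$ as in the proof of Proposition~\ref{prop:closed}.

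\subsection{Permanence properties}

\begin{cor}
Let $H$ and $K$ be Donkin subgroups of $G$.
\begin{enumerate}
\item If $HK$ is closed in $G$, then $H \cap K$ is a Donkin subgroup of $G$.
\item If $K$ is connected and contains $H$, then $H$ is a Donkin subgroup of $K$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), the scheme $G/H \times G/K$ is good by Theorem~\ref{thm:main} and (F2). Its base point has stabilizer $H \cap K$, and has closed orbit since $HK$ is closed. For (2), $G/H$ is a good $K$-scheme in which $K/H$ is a closed orbit.
\end{proof}

\subsection{Nilpotent centralizers}

Let us explain how the theorem of Achar--Hardesty~\cite{ah} fits into this picture. Assume the standard hypotheses: $p$ is good, the derived group of $G$ is simply connected, and $\mathfrak{g}=\mathrm{Lie}(G)$ has a nondegenerate invariant form. Then $k[\mathfrak{g}]$ is good~\cite[II.4.22]{jantzen}.

Let $e \in \mathfrak{g}$ be nilpotent, with associated cocharacter $\lambda$, and set $L=L_\lambda$. The orbit $L \cdot e$ is open in the weight space $\mathfrak{g}(2)$, and $C_L(e)$ is a Levi factor of $C_G(e)$; see~\cite[\S 5]{jantzen-nilp}. So this orbit is affine, and is the complement of the zero set of an $L$-semi-invariant polynomial $f$. It therefore embeds as the closed subset
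\[
\{(y,z) \mid y \in \mathfrak{g}(2), \ z f(y)=1\}
\]
of the good $L$-scheme $\mathfrak{g} \times \mathbb{A}^1$, where $L$ acts on $\mathbb{A}^1$ through a character. By Theorem~\ref{thm:main}, $C_L(e)$ is a Donkin subgroup of $L$, and hence of $G$.

\subsection{Nearby cycles}

We end with the setting of~\cite{alrr}. Let $\cG$ be a special parahoric model of a connected reductive group over $\mathbb{F}(\!(t)\!)$, with $\mathbb{F}$ algebraically closed. Let $\Bbbk$ be a finite field whose characteristic $\ell$ is invertible in $\mathbb{F}$. The inertia group $I$ acts on the dual group $G^\vee_\Bbbk$, preserving a pinning.

The main theorem of~\cite{alrr} identifies the category of equivariant perverse $\Bbbk$-sheaves on the twisted affine Grassmannian $\mathrm{Gr}_\cG$ with the category of representations of $(G^\vee_\Bbbk)^I$. Under this equivalence and the usual geometric Satake equivalence, the nearby cycles functor $\Psi_\cG$ becomes restriction from $G^\vee_\Bbbk$.

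\begin{cor}
\label{cor:nearby}
Assume that the fixed point scheme $(G^\vee_\Bbbk)^I$ is smooth and connected. Then $\Psi_\cG$ sends perverse sheaves with a standard, resp.~costandard, filtration to perverse sheaves with a standard, resp.~costandard, filtration. In particular it preserves tilting perverse sheaves.
\end{cor}

\begin{proof}
Both categories of perverse sheaves are highest weight categories, see~\cite[\S 6.5]{alrr}. The Satake equivalences match simple objects according to their highest weights, and respect the orders. So they send standard and costandard objects to Weyl and dual Weyl modules. By (F1), goodness can be checked after extending scalars to $\overline{\Bbbk}$. The claim for costandard filtrations is then Theorem~\ref{thm:fixed}\eqref{it:fixed-1}. The claim for standard filtrations follows by taking dual representations.
\end{proof}

\end{document}
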